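\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\def\CC{\mathbf{C}}\def\RR{\mathbf{R}}\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}
\def\PP{\mathbf{P}}\def\HH{\mathbf{H}}\def\TT{\mathbf{T}}
\def\Qbar{\overline{\QQ}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\df}{def}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{obs}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Derivatives of modular functions at algebraic points]{Algebraic independence of derivatives of modular functions at algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J85, 11J89, 11J91, 11J95, 14K20}
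\keywords{Periods of abelian varieties; higher Ramanujan equations; modular Schanuel conjecture; universal vector extension}

\begin{document}

\begin{abstract}
We prove that $j(\tau)$, $j'(\tau)$, $j''(\tau)$ are algebraically independent for every cubic irrationality $\tau$ in the upper half-plane. We also study Fonseca's solutions of the higher Ramanujan equations at algebraic points without complex multiplication, where the corresponding abelian varieties have no model over a number field. Together with $\pi$, their values generate a field of transcendence degree at least $3$ at every algebraic point of the Siegel space of genus $g\ge2$ with endomorphism ring $\ZZ$. In the Hilbert-Blumenthal case of degree $g$, the transcendence degree is at least $g$ at a dense set of such points.

These results follow from a single lower bound for the transcendence degree of any field over which a rational subspace of the homology of an abelian variety is defined in de Rham homology. The bound grows as the subspace comes closer to being a Hodge substructure.
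\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $X$ be an abelian variety over a subfield $k$ of $\CC$, and let $\mathcal P(X/k)$ be the field generated over $k$ by its periods of the first and second kind. Grothendieck's Period Conjecture, in the form given by André (\cite{andre} 23.4), predicts that $\trdeg_\QQ\mathcal P(X/k)$ is at least the dimension of the Mumford-Tate group of $X$. The field $k$ is allowed to be transcendental. For elliptic curves, Chudnovsky \cite{chudnovsky} proved the lower bound $2$, which also follows from Nesterenko's theorem \cite{nesterenko} on the Eisenstein series $E_2$, $E_4$, $E_6$.

With a view to going further, Fonseca \cite{fonseca} constructed higher dimensional analogs of $(E_2,E_4,E_6)$. They are holomorphic solutions
$$\varphi_g:\HH_g\to B_g(\CC),\qquad \varphi_F:\HH^g\to B_F(\CC)$$
of the \emph{higher Ramanujan equations}, in the Siegel case and in the Hilbert-Blumenthal case attached to a totally real field $F$ of degree $g$. If $X_\tau$ is the abelian variety attached to $\tau$, and $k_\tau$ is the algebraic closure of its field of moduli, then
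\begin{equation}\label{eq-fonseca}
\trdeg_\QQ\mathcal P(X_\tau/k_\tau)=\trdeg_\QQ\QQ(\pi,\tau,\varphi_g(\tau)),
\end{equation}
and likewise for $\varphi_F$ (\cite{fonseca} Theorem 1.8 and its Hilbert-Blumenthal analog). He conjectured that $\trdeg_\QQ\QQ(\varphi_F(\tau))\ge3$ when $F$ is quadratic and $\tau$ lies on no Hirzebruch-Zagier divisor (\cite{fonseca} Conjecture 1.13).

In December 2026, OpenAI announced proofs of Schanuel's conjecture \cite{oai1} and of far-reaching results on periods over number fields \cite{oai2}, including the Period Conjecture for abelian varieties with complex multiplication. We know these manuscripts only through secondary accounts, chiefly \cite{wang} and \cite{xiang}, and we do not use them.

This paper concerns abelian varieties which are \emph{not} defined over a number field. The first test case is that of an algebraic point $\tau$ without complex multiplication. At such a point, $k_\tau$ is transcendental by the theorems of Schneider \cite{schneider}, Shiga-Wolfart \cite{sw}, and Cohen \cite{cohen}, and the Period Conjecture becomes a modular counterpart of the Hermite-Lindemann theorem.

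\subsection{The elliptic case}

The modular Schanuel conjecture with derivatives (cf. \cite{aek}) predicts that $j(\tau)$, $j'(\tau)$, $j''(\tau)$ are algebraically independent for every algebraic $\tau\in\HH$ of degree at least $3$. We prove this in degree $3$.

\begin{theorem}[see Paragraph \ref{par-elliptic}]\label{intro-cubic}
Let $\tau\in\HH$ be algebraic of degree $3$ over $\QQ$. Then $j(\tau)$, $j'(\tau)$, and $j''(\tau)$ are algebraically independent over $\QQ$. Equivalently, so are
$$\pi E_2(\tau),\qquad \pi^2E_4(\tau),\qquad \pi^3E_6(\tau).$$
\end{theorem}

This applies for instance to $\tau=\sqrt[3]{2}\,e^{2\pi i/3}$. We know of no algebraic point at which the conclusion had been established before. It follows that a non-zero quasimodular form of level $1$ and of a given weight, with algebraic coefficients, never vanishes at a cubic irrationality.

\subsection{The Siegel and Hilbert-Blumenthal cases}

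In genus at least $2$, we pass Chudnovsky's bound with no restriction on the degree of $\tau$.

\begin{theorem}[see Theorem \ref{thm-real}]\label{intro-siegel}
Let $g\ge2$, and let $\tau\in\HH_g$ have algebraic entries. If $\End(X_\tau)=\ZZ$, then
$$\trdeg_\QQ\QQ(\pi,\varphi_g(\tau))\ge3.$$
\end{theorem}

In the presence of real multiplication, we obtain arbitrarily large transcendence degrees. Let $\sigma_1,\ldots,\sigma_g$ be the real embeddings of $F$.

\begin{theorem}[see Theorem \ref{thm-hilbert}]\label{intro-hilbert}
Let $\tau\in\HH^g$ have algebraic coordinates, and assume that $\End^0(X_\tau)=F$.
\begin{enumerate}
\item If there is an irreducible cubic $P\in F[x]$ such that $P^{\sigma_j}(\tau_j)=0$ for every $j$, then $\trdeg_\QQ\QQ(\pi,\varphi_F(\tau))\ge3$.
\item If $\tau$ differs from a CM point in a single coordinate, then $\trdeg_\QQ\QQ(\pi,\varphi_F(\tau))\ge g$.
\end{enumerate}
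\end{theorem}

The points as in (2) are dense in $\HH^g$ (Remark \ref{rem-dense}). We also prove a lower bound for abelian varieties of unitary type (Theorem \ref{thm-unitary}); it equals $(m+1)/2$ in signature $(m-1,1)$ over an imaginary quadratic field.

\subsection{The Hodge defect}

All these statements come from one inequality. Let $X$ be a complex abelian variety, and let $Y$ be a subspace of $H_1(X,\QQ)$. The \emph{Hodge defect} $\df Y$ is the codimension, in the real span of $Y$ inside $\Lie X$, of its largest complex subspace. We call $Y$ \emph{semistable} if no abelian subvariety contains more than its proportional share of $Y$. Finally, $X$ is \emph{admissible} if it is defined over $\Qbar$, or if it satisfies a Diophantine condition which holds whenever $\tau$ is algebraic. Precise definitions are given in Section \ref{sec-defect}.

\begin{theorem}[see Theorem \ref{thm-main}]\label{intro-main}
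Let $X$ be an admissible abelian variety over a subfield $K$ of $\CC$, and let $Y$ be a non-zero proper semistable subspace of $H_1(X(\CC),\QQ)$. If $Y\otimes\CC$ is defined over $K$ in de Rham homology, then
$$\trdeg_\QQ K\ \ge\ \frac{\dim Y\cdot\operatorname{codim}Y}{\dim X\cdot\df Y}.$$
\end{theorem}

We apply it to a power of $X_\tau$, and to a subspace $Y$ of small defect built from the algebraic equations satisfied by $\tau$. In Theorem \ref{intro-cubic} the equation is the minimal polynomial. In Theorem \ref{intro-siegel} it is the symmetry of the matrix $\tau$.

The proof takes place on the universal vector extension of $X$, with theta functions whose degree along the vector group is much larger than their level. We restrict them to the real torus spanned by $Y$. Along the complex directions of this torus, their spectrum is \emph{exactly} bounded. Approximating them to high precision therefore has a cost only in the $\df Y$ remaining directions, and this accounts for the denominator above.

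\subsection{Scholia}

\subsubsection{}
The frame of the argument is classical: an auxiliary function given by the box principle, a multiplicity estimate, and Philippon's criterion \cite{philippon-crit}. The closest earlier work known to us is Waldschmidt's, on large transcendence degrees in algebraic groups \cite{waldschmidt86} and on the gain obtained from periods in several variables \cite{waldschmidt88}. For a subspace of $\Lie X$ of dimension $n$ spanned by a group of periods of rank $\kappa$, our defect is the quantity $2n-\kappa$ familiar from that theory.

The multiplicity estimate of Section \ref{sec-mult} is Philippon's \cite{philippon-zeros}; we repeat his argument because our projective embedding varies. Passing to high powers is the usual ``Landau trick'', and the operator calculus in Section \ref{sec-torus} is that of the harmonic oscillator. What we add is the estimate with two independent degrees on the universal extension (Proposition \ref{prop-dim}), the resulting inequality, and the subspaces of Section \ref{sec-values}.

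\subsubsection{}
We do not prove Fonseca's conjecture. Theorem \ref{intro-hilbert} requires adjoining $\pi$, and at a general point of a Hilbert modular surface we have found no subspace giving more than $2$. Admissibility is a technical hypothesis of the kind usual in this subject, and we cannot remove it when both $\tau$ and $k_\tau$ are transcendental. In Theorem \ref{intro-cubic}, one expects $\pi$ to be independent from the three given numbers; our method only sees quotients of periods and does not reach this. In view of \cite{oai2}, we claim no novelty for the conclusions when $X$ is defined over $\Qbar$.

\section*{Terminology and conventions}

\subsection{}
For a complex abelian variety $X$ of dimension $g$, we set $\Lambda=H_1(X,\ZZ)$ and $H=\Lambda\otimes\QQ$. Integration identifies $H_\CC$ with the dual of $H^1_{\rm dR}(X/\CC)$, so that a model of $X$ over $K\subset\CC$ endows $H_\CC$ with a $K$-structure, called the \emph{de Rham} $K$-structure. We denote by $F^0$ the kernel of $H_\CC\to\Lie X$; thus $H_\CC=F^0\oplus\overline{F^0}$.

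\subsection{}\label{conv-hodge}
A \emph{Hodge subspace} of $H$ is a subspace $H_1(B,\QQ)$, where $B$ is an abelian subvariety. Suppose that $M=\End^0(X)$ is a commutative field, and let $R$ be an $M$-vector space of dimension $r$. We regard $H\otimes_MR$ as the homology of $X^r$, the Hodge structure being carried by the \emph{first} factor only. By Poincaré's reducibility theorem, its Hodge subspaces are the $H\otimes_MR'$, where $R'$ is an $M$-subspace of $R$.

\subsection{}
In Sections \ref{sec-theta} to \ref{sec-proof}, the letter $c$ denotes a positive constant, independent of the parameters $D$, $N$, $U$, and of orders of differentiation. It may change from line to line.

\part{A lower bound for transcendence degrees}

\section{Semistable subspaces and their Hodge defect}\label{sec-defect}

In this section we state our main theorem, and we reduce it to a slightly weaker inequality.

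\subsection{Definitions}

Let $X$ be a complex abelian variety of dimension $g$, and let $Y\subset H$ be a subspace of dimension $y$.

\begin{defi}
The \emph{Hodge defect} of $Y$ is $\df Y=y-2\dim_\CC(Y_\CC\cap F^0)$. We say that $Y$ is \emph{semistable} if
\begin{equation}\label{eq-ss}
\dim(Y\cap C)\le\frac{y}{2g}\dim C
\end{equation}
for every Hodge subspace $C$ of $H$.
\end{defi}

The defect is non-negative, and it vanishes exactly when $Y$ is a Hodge subspace. Hence, if $Y$ is semistable and $0<y<2g$, then $\df Y\ge1$, and we may set
$$\mu(Y)=\frac{y(2g-y)}{g\df Y}.$$

For $A\in\End_\ZZ(\Lambda)$, let $\bar A:F^0\to H_\CC/F^0$ be the induced map. It vanishes if and only if $A$ comes from an endomorphism of $X$. We fix arbitrary norms.

\begin{defi}
We say that $X$ is \emph{admissible} if it has a model over $\Qbar$, or if for every $\varepsilon>0$ there is $c_\varepsilon>0$ such that
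\begin{equation}\label{eq-dioph}
\|\bar A\|\ge c_\varepsilon\exp(-\|A\|^\varepsilon)\quad\text{whenever }A\in\End_\ZZ(\Lambda)\text{ and }\bar A\ne0.
\end{equation}
\end{defi}

Powers of an admissible abelian variety are admissible, as one sees by writing $A$ in blocks. If $\tau$ is algebraic, then $X_\tau$ is admissible. Indeed, $F^0$ then has a basis in $H\otimes\Qbar$, so the entries of $\bar A$ are fixed linear forms with algebraic coefficients in those of $A$, and Liouville's inequality gives (\ref{eq-dioph}).

\subsection{Formal properties}

\begin{lemma}\label{lem-formal}
Let $Y$ be semistable.
\begin{enumerate}
\item The subspace $Y^m\subset H^m$ is semistable, of defect $m\df Y$.
\item The orthogonal $Y^\perp$ for a polarization is semistable, of defect $\df Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\subset H^m$ be a Hodge subspace. The graded pieces of the filtration $(C\cap H^i)_i$ are Hodge subspaces $C_i$ of $H$, and $\dim(Y^m\cap C)\le\sum_i\dim(Y\cap C_i)$. This gives (1).

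If $C\subset H$ is a Hodge subspace, so is $C^\perp$, and
$$\dim(Y^\perp\cap C)=\dim C-y+\dim(Y\cap C^\perp)\le\Big(1-\frac y{2g}\Big)\dim C.$$
As $F^0$ is Lagrangian, we similarly have $\dim(Y^\perp_\CC\cap F^0)=g-y+\dim(Y_\CC\cap F^0)$. This gives (2).
\end{proof}

\begin{lemma}\label{lem-sym}
Let $L$ be a subfield of $\End^0(X)$ preserving $Y$. If (\ref{eq-ss}) holds for every $L$-stable Hodge subspace, then $Y$ is semistable.
\end{lemma}

\begin{proof}
The function $e(C)=\dim(Y\cap C)-\frac y{2g}\dim C$ satisfies $e(C+C')+e(C\cap C')\ge e(C)+e(C')$. Among the Hodge subspaces maximizing $e$, there is therefore a largest one, and it is stable under $L^\times$.
\end{proof}

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm-main}
Let $X$ be an admissible complex abelian variety, endowed with a model over $K\subset\CC$. Let $Y\subset H$ be semistable, with $0<y<2g$. If $Y_\CC$ is defined over $K$ for the de Rham $K$-structure, then $\trdeg_\QQ K\ge\mu(Y)$.
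\end{theorem}

The rest of Part 1 is devoted to the following statement.

\begin{prop}\label{prop-weak}
Under the hypotheses of Theorem \ref{thm-main}, assume moreover that $y\ge g$. Then
$$\trdeg_\QQ K\ge\frac{y(2g-y)}{g(\df Y+2)}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-main}, assuming Proposition \ref{prop-weak}]
Choose a polarization defined over $K$. Its Betti and de Rham forms are proportional, so $Y^\perp_\CC$ is defined over $K$. By Lemma \ref{lem-formal} (2), we may replace $Y$ by $Y^\perp$ if necessary, and assume that $y\ge g$. Proposition \ref{prop-weak}, applied to $(X^m,Y^m)$, gives
$$\trdeg_\QQ K\ge \frac{y(2g-y)}{g(\df Y+2/m)}$$
for every $m\ge1$. Let $m$ tend to infinity.
\end{proof}

\section{Theta functions on the universal vector extension}\label{sec-theta}

We describe here the sections from which our auxiliary function will be built.

\subsection{The spaces $\Theta(D,N)$}\label{par-theta}

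Let $E$ be the universal vector extension of $X$. It is defined over any field of definition of $X$, its Lie algebra is $H_\CC$ with its de Rham structure, and $E(\CC)=H_\CC/\Lambda$ (\cite{deligne} 10.1). It is an $F^0$-torsor over $X$. Let $\rho:\overline E\to X$ be the associated $\PP^g$-bundle, and let $I=\overline E\setminus E$. Translations of $E$ extend to $\overline E$ and preserve $I$.

Fix a symmetric ample line bundle $\mathcal L$ on $X$, with Appell-Humbert datum $(h,\chi)$ (\cite{bl} 2.2). Choose $h$-orthonormal coordinates $z=(z_1,\ldots,z_g)$ on $\Lie X$. We regard them as linear forms on $H_\CC$, and we set $w(v)=\overline{z(\bar v)}$. Then $(z,w)$ are linear coordinates on $H_\CC$, in which $F^0=\{z=0\}$ and $H_\RR=\{w=\bar z\}$. The alternating form
$$\omega(v,v')=\frac\pi2\big(z(v)\cdot w(v')-z(v')\cdot w(v)\big)$$
is purely imaginary on $H_\RR$.

For integers $D\ge1$ and $N\ge0$, let $\Theta(D,N)$ be the space of functions $f=e^{-\pi D\,z\cdot w/2}\,p(z,w)$ on $H_\CC$, where $p$ is entire and is a polynomial of degree $\le N$ in $w$, such that
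\begin{equation}\label{eq-auto}
f(v+\lambda)=\chi(\lambda)^De^{D\omega(v,\lambda)}f(v)\qquad(\lambda\in\Lambda).
\end{equation}
Equation (\ref{eq-auto}) says that $p$ transforms by the canonical factor of automorphy of $\mathcal L^D$. By GAGA,
$$\Theta(D,N)=H^0(\overline E,\mathcal L_{D,N}),\qquad\text{where }\mathcal L_{D,N}=(\rho^*\mathcal L^D)(NI).$$
On $H_\RR$, the function $|f|$ is $\Lambda$-periodic; we denote its maximum by $\|f\|_\infty$.

For $u\in H_\CC$, set $\nabla_uf(v)=\partial_uf(v)-D\omega(u,v)f(v)$. This operator preserves (\ref{eq-auto}), and it acts on $p$ as $\partial_u-\pi D\,z(u)\cdot w$. Hence it maps $\Theta(D,N)$ to $\Theta(D,N+1)$, and it \emph{lowers} the degree in $w$ when $u\in F^0$. Moreover,
\begin{equation}\label{eq-comm}
[\nabla_u,\nabla_{u'}]=2D\omega(u,u').
\end{equation}

\begin{lemma}\label{lem-deriv}
Let $\theta\in\Theta(D,0)$, and let $u_1,\ldots,u_j$ lie in a fixed bounded subset of $H_\CC$. Then
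$$\|\nabla_{u_1}\cdots\nabla_{u_j}\theta\|_\infty\le(cDj)^{j/2}\|\theta\|_\infty.$$
\end{lemma}

\begin{proof}
Set $S_uf(v)=e^{-D\omega(u,v)}f(v+u)$. Then $\nabla_u=\frac{d}{dt}S_{tu}|_{t=0}$ and $S_uS_{u'}=e^{D\omega(u,u')}S_{u+u'}$. Writing $\theta=e^{-\pi Dz\cdot w/2}p(z)$, we have $|p(z)|\le e^{\pi D|z|^2/2}\|\theta\|_\infty$. It follows that, for $v\in H_\RR$ and $u\in H_\CC$,
$$|S_u\theta(v)|\le\exp\Big(\frac{\pi D}2\big(|z(u)|^2-\operatorname{Re}z(u)\cdot w(u)\big)\Big)\|\theta\|_\infty.$$
Hence $|S_{t_1u_1}\cdots S_{t_ju_j}\theta(v)|\le\exp\big(cD(\sum|t_i|)^2\big)\|\theta\|_\infty$. Apply Cauchy's inequality on $|t_1|=\cdots=|t_j|=(Dj)^{-1/2}$.
\end{proof}

\subsection{A linearly independent family}\label{par-family}

Suppose given sections $\theta_0,\ldots,\theta_g$ of $\mathcal L$ without common zero, with $\theta_0$ even and $\theta_0(0)\ne0$. Suppose also given $\partial_1,\ldots,\partial_g\in\Lie E$ lifting a basis of $\Lie X$. Let $\mathcal B(D,N)$ be the family of the sections
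$$\nabla_{\partial_1}^{n_1}\cdots\nabla_{\partial_g}^{n_g}\big(\theta_0^{m_0}\cdots\theta_g^{m_g}\big)\in\Theta(D,N),\qquad\textstyle\sum n_i\le N,\quad\sum m_i=D.$$
It has at least $(DN)^g/g!^2$ members, and they are linearly independent. Indeed, $(\theta_0:\cdots:\theta_g)$ is a finite map onto $\PP^g$, so the monomials in the $\theta_i$ are independent. The part of highest degree in $w$ of the above section is such a monomial times $\prod_i(-\pi D\,z(\partial_i)\cdot w)^{n_i}$, and the linear forms $z(\partial_i)\cdot w$ are independent.

By Lemma \ref{lem-deriv}, every $e\in\mathcal B(D,N)$ satisfies
\begin{equation}\label{eq-bound}
\|\nabla_{u_1}\cdots\nabla_{u_j}e\|_\infty\le c^D\big(cD(j+N)\big)^{(j+N)/2}
\end{equation}
for all unit vectors $u_1,\ldots,u_j$.

Consider the rational functions $x_l=\theta_l/\theta_0$ and $\xi_i=\nabla_{\partial_i}\theta_0/\theta_0$ on $E$. They are regular on the affine open subset $E_0=\{\theta_0\ne0\}$, and the members of $\mathcal B(D,N)$ may be written as
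\begin{equation}\label{eq-alg}
\theta_0^D\cdot(\partial_1+D\xi_1)^{n_1}\cdots(\partial_g+D\xi_g)^{n_g}\big(x_1^{m_1}\cdots x_g^{m_g}\big).
\end{equation}

\begin{lemma}\label{lem-xi}
The function $\xi_i$ is the only rational function on $E$ which vanishes at $0$ and is such that $\xi_i+\partial_ix_l/x_l$ is regular on $\{\theta_l\ne0\}$ for every $0\le l\le g$. In particular, if $X$, $\mathcal L$, the $\theta_l$, and $\partial_i$ are defined over $K$, so is $\xi_i$.
\end{lemma}

\begin{proof}
We have $\xi_i+\partial_ix_l/x_l=\nabla_{\partial_i}\theta_l/\theta_l$, and $\xi_i(0)=0$ because $\theta_0$ is even. Two solutions differ by a regular function on $E$. Such a function is $\Lambda$-periodic and polynomial in $w$, and its Fourier expansion on $H_\RR/\Lambda$ shows that it is constant. The last assertion follows by invariance under $\operatorname{Aut}(\CC/K)$.
\end{proof}

\section{Restriction to a real subtorus}\label{sec-torus}

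This section contains the analytic part of the proof. Let $Y\subset H$ be a subspace of dimension $y\ge1$, and set
$$a=\dim(Y_\CC\cap F^0),\qquad b=\df Y=y-2a,\qquad\TT=Y_\RR/(Y\cap\Lambda).$$
We fix a real number $\kappa>1$. We assume that $N$ is large and that $1\le D\le N$, and we set $U=\lceil N^\kappa\rceil$.

\subsection{Approximation by a space of small dimension}

Functions on $Y_\RR$ satisfying (\ref{eq-auto}) for $\lambda\in Y\cap\Lambda$ are the sections of a Hermitian line bundle on $\TT$, on which $\nabla$ is a unitary connection. Let $L^2(\TT)$ be the Hilbert space of its square integrable sections, with norm $\|\cdot\|_2$.

\begin{prop}\label{prop-dim}
There is a subspace $\mathcal V\subset L^2(\TT)$ with
$$\dim\mathcal V\le c\,(DN)^a(DU)^{b/2}$$
such that the restriction of every $e\in\mathcal B(D,N)$ lies within distance $\exp(-3U)$ of $\mathcal V$.
\end{prop}

\begin{proof}
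Identify $H_\RR$ with $\Lie X$. The largest complex subspace $Y_1$ of $Y_\RR$ has complex dimension $a$, and we may assume that it is $\CC^a\times0$ in the coordinates $z$. Let $Y_2$ be its orthogonal in $Y_\RR$; then $\omega(Y_1,Y_2)=0$. Choose an orthonormal basis $u_1,\ldots,u_y$ of $Y_\RR$ whose first $2a$ vectors span $Y_1$, and set
$$\Delta_1=-\sum_{i\le2a}\nabla_{u_i}^2,\qquad\Delta=-\sum_{i\le y}\nabla_{u_i}^2.$$
These symmetric operators commute by (\ref{eq-comm}), and $\Delta$ is elliptic. Thus $L^2(\TT)$ has an orthonormal basis of smooth joint eigenvectors. Let $\mathcal V$ be the span of those whose eigenvalues are at most $4\pi DN+2\pi aD$ for $\Delta_1$, and at most $c'DU$ for $\Delta$. The constant $c'$ is chosen in Step 2.

\emph{Step 1: the complex directions.} For $i\le a$, let $\bar\nabla_i$ be the covariant derivative along $\partial/\partial w_i\in Y_\CC\cap F^0$. Its formal adjoint on $\TT$ is $\bar\nabla_i^*=-\nabla_{\partial/\partial z_i}$, and $[\bar\nabla_i,\bar\nabla_l^*]=\pi D\delta_{il}$. Setting $\Pi=\sum_i\bar\nabla_i^*\bar\nabla_i$, we get $\Delta_1=4\Pi+2\pi aD$ and $\Pi\bar\nabla_i=\bar\nabla_i(\Pi-\pi D)$. By induction,
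$$\sum_{i_0,\ldots,i_N}\bar\nabla_{i_0}^*\cdots\bar\nabla_{i_N}^*\bar\nabla_{i_N}\cdots\bar\nabla_{i_0}=\Pi(\Pi-\pi D)\cdots(\Pi-N\pi D).$$
The left hand side kills $\Theta(D,N)$, because each $\bar\nabla_i$ lowers the degree in $w$. Hence $e$ is orthogonal to every eigenvector of $\Delta_1$ of eigenvalue greater than $4\pi DN+2\pi aD$.

\emph{Step 2: the remaining directions.} By Step 1 and (\ref{eq-bound}), the distance from $e$ to $\mathcal V$ is at most
$$(c'DU)^{-U}\|\Delta^Ue\|_2\le(c/c')^U\,c^D(cDU)^{N/2},$$
where $c$ does not depend on $c'$. Take $c'=c\exp(4)$. Since $N\log N=o(U)$, the distance is at most $\exp(-3U)$.

\emph{Step 3: the dimension of $\mathcal V$.} Let $0<\eta<1$. Set $s_i=\eta(DN)^{-1/2}$ for $i\le2a$, and $s_i=\eta(DU)^{-1/2}$ for $i>2a$. By the definition of $\mathcal V$,
\begin{equation}\label{eq-energy}
\sum_is_i^2\|\nabla_{u_i}f\|_2^2\le c\eta^2\|f\|_2^2\qquad(f\in\mathcal V).
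\end{equation}
Tile $Y_\RR$ by boxes with edges $s_iu_i$, and keep those which meet a fixed bounded fundamental domain of $\TT$. There are at most $c\eta^{-y}(DN)^a(DU)^{b/2}$ of them, and they cover $\TT$ with multiplicity at most $c$.

On a box $Q$ with center $v_0$, set $f_Q(v)=\exp(-D\omega(v,v_0))f(v)$. Then $|f_Q|=|f|$, and
$$s_i|\partial_{u_i}f_Q|\le s_i|\nabla_{u_i}f|+s_iD|\omega(u_i,v-v_0)||f|\le s_i|\nabla_{u_i}f|+c\eta^2|f|.$$
Suppose that $f\in\mathcal V$, and that $f_Q$ has mean zero on $Q$ for every box we kept. Poincaré's inequality gives $\int_Q|f_Q|^2\le\sum_is_i^2\int_Q|\partial_{u_i}f_Q|^2$. Summing over $Q$ and using (\ref{eq-energy}), we obtain $\|f\|_2^2\le c\eta^2\|f\|_2^2$, with $c$ independent of $\eta$. For a fixed small $\eta$, this forces $f=0$. Hence $\dim\mathcal V$ is at most the number of boxes.
\end{proof}

\subsection{The auxiliary function}

We now assume that $g\le y<2g$, and we choose
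\begin{equation}\label{eq-param}
\delta=\frac yg-1\in[0,1),\qquad D=\lfloor N^\delta\rfloor,\qquad 1<\kappa<1+\frac{y(2g-y)}{g(b+2)}.
\end{equation}

\begin{prop}\label{prop-aux}
Fix a basis $d_1,\ldots,d_y$ of $Y_\CC$, regarded as derivations, and a constant $c_2\ge1$. For $N$ large, there is a non-trivial linear combination $f$ of $\mathcal B(D,N)$, with integer coefficients of absolute value at most $\exp(N)$, such that
$$\big|d^\nu(f/\theta_0^D)(0)\big|\le\exp\Big(-\frac U{y+4}\Big)\qquad\text{for }|\nu|\le c_2N.$$
\end{prop}

\begin{proof}
Let $n$ be the cardinality of $\mathcal B(D,N)$, and let $n'=\dim\mathcal V$. Since $DN\asymp N^{y/g}$, we have
$$Nn\gg N^{1+y},\qquad Un'\ll N^{\kappa+y^2/2g+(\kappa-1)b/2}.$$
By (\ref{eq-param}), it follows that $Nn>7Un'$ for $N$ large.

There are more than $\exp(Nn)$ combinations with integer coefficients in $[0,\exp(N)]$. By (\ref{eq-bound}), their orthogonal projections to $\mathcal V$ lie in the ball of radius $\exp(U)$. This ball is covered by at most $\exp(7Un')$ balls of radius $\exp(-2U)$, one of which must contain two projections. Let $f$ be the difference of the two corresponding combinations. By Proposition \ref{prop-dim},
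$$\|f\|_2\le2\exp(-2U)+n\exp(N-3U)\le3\exp(-2U).$$

By (\ref{eq-bound}), the covariant derivatives of $f$ of order $\le2c_2N+1$ along unit vectors are bounded on $H_\RR$ by $\Gamma=\exp(cN\log N)$. Let $u\in Y_\RR$ be a unit vector, let $j\le c_2N$, and set $\phi=\nabla_u^jf$. Integrating by parts,
$$\|\phi\|_2^2\le\|\nabla_u^{2j}f\|_2\|f\|_2\le\exp(-U).$$
The function $|\phi|$ is $\Gamma$-Lipschitz on $Y_\RR$, so it is at least $|\phi(0)|/2$ on the ball of radius $|\phi(0)|/2\Gamma\le1/2$ about $0$. Therefore $|\phi(0)|^{y+2}\le c\,\Gamma^y\exp(-U)$.

As $\omega(u,u)=0$, we have $\phi(0)=\partial_u^jf(0)$. Thus $|\partial_u^jf(0)|\le\exp(-U/(y+3))$, and polarization gives $|d^\nu f(0)|\le c^{|\nu|}\exp(-U/(y+3))$ for $|\nu|\le c_2N$. Finally, $|d^\nu(\theta_0^{-D})(0)|\le|\nu|!\,c^{D+|\nu|}$ by Cauchy's inequality, and we conclude by the Leibniz rule.
\end{proof}

\section{A multiplicity estimate}\label{sec-mult}

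We keep the data of Paragraphs \ref{par-theta} and \ref{par-family}. For an abelian subvariety $B$ of dimension $\beta$, we set $\deg B=(\mathcal L^\beta\cdot B)$.

Let $G$ be a connected algebraic subgroup of $E$. Its image $B$ in $X$ is an abelian subvariety, and $G\cap F^0$ is a vector space. Since $G\to B$ has contractible fibers, $G$ and $B$ have the same period lattice. Hence
\begin{equation}\label{eq-lie}
H_1(B,\CC)\subset\Lie G\subset H_1(B,\CC)+F^0.
\end{equation}

\begin{prop}[cf. \cite{philippon-zeros} Théorème 2.1]\label{prop-mult}
Let $W\subset\Lie E$ be a complex subspace, and let $D,N,T\ge1$ be integers. Suppose that a non-zero $f\in\Theta(D,N)$ vanishes at $0$ to order $>2gT$ along $W$. Then there is a connected algebraic subgroup $G\ne E$ such that
$$T^\ell\deg B\le c_0\,D^{g-\beta}N^{g-\gamma}.$$
Here $B$ is the image of $G$ in $X$, $\beta=\dim B$, $\gamma=\dim(G\cap F^0)$, and $\ell=\dim W/(W\cap\Lie G)$. The constant $c_0$ depends only on $g$ and $\deg X$.
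\end{prop}

\begin{proof}
Write $\mathcal M=\mathcal L_{D,N}$. The sections $\theta_l^D$ generate $\mathcal M$ on $E$, and the sections $\nabla_u^N\theta_l^D$ generate it along $I$. As $N$ is arbitrary, $I$ is nef. We have $I\cong X\times\PP(F^0)$, with normal bundle pulled back from the second factor, so that $I^{g+1}=0$. Since also $(\rho^*\mathcal L)^{g+1}=0$, we obtain
\begin{equation}\label{eq-deg}
(\mathcal M^{2g})=\binom{2g}gD^gN^g\deg X,\qquad(\mathcal M^{\beta+\gamma}\cdot\overline G)\ge D^\beta N^\gamma\deg B
\end{equation}
for every connected subgroup $G$. For the inequality, use nefness to keep only the term $(\rho^*\mathcal L)^\beta\cdot I^\gamma$, and note that the fibers of $\overline G\to B$ are linear spaces of dimension $\gamma$.

For $0\le r\le2g$, let $Z_r\subset E$ be the Zariski-closed set where $f$ vanishes to order $>rT$ along $W$. These sets decrease, contain $0$, and have dimension $<2g$. Hence $\dim Z_r=\dim Z_{r+1}$ for some $r<2g$. Let $V$ be a component of $Z_{r+1}$ of maximal dimension, and let $G$ be the neutral component of its stabilizer; then $G\ne E$. A translate of $V$ contained in $Z_r$ is one of the finitely many components of $Z_r$. Therefore $G$ is an irreducible component of
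$$\Sigma=\{x\in E\mid x+V\subset Z_r\}.$$

Let $\mathcal I\subset\mathcal O_E$ be the ideal generated locally by the functions $x\mapsto(d^\nu\phi)(x+v)$. Here $v\in V$, $\phi$ is a local equation of $f$, and $d^\nu$ is a derivative of order $\le rT$ along $W$. The zero set of $\mathcal I$ is $\Sigma$.

We claim that $\mathcal I\otimes\mathcal M^2$ is generated on $E$ by global sections of $\mathcal M^2$ on $\overline E$. Let $f'\in\Theta(D,N)$. As $\mathcal L$ is symmetric and $I$ is invariant under translations, $f(x+x')f'(x-x')$ is a section of $\mathcal M^2\boxtimes\rho^*\mathcal L^{2D}$ on $\overline E\times E$. Trivialize the second factor near $v\in V$, and differentiate in $x'$ along $W$, at most $rT$ times, at $x'=v$. We get global sections of $\mathcal M^2$. By the Leibniz rule, they lie in $\mathcal I\otimes\mathcal M^2$, and they generate the part of $\mathcal I$ coming from $v$ wherever $f'(x-v)\ne0$. This proves the claim.

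Since $G+V\subset Z_{r+1}$, every derivative of order $\le T$ along $W$ of a section of $\mathcal I$ vanishes on $G$. Let $\mathcal O$ be the local ring of $E$ at the generic point of $G$. Choose $d_1,\ldots,d_\ell\in W$ independent modulo $\Lie G$, and $t_1,\ldots,t_\ell$ in the maximal ideal of $\mathcal O$ with $d_it_l|_G=\delta_{il}$. Impose the conditions $d^\nu\phi|_G=0$, for $\nu\in\ZZ_{\ge0}^\ell$ with $|\nu|\le T$, one at a time by increasing $|\nu|$. This produces a chain of ideals of $\mathcal O$ containing $\mathcal I$, which is strictly decreasing, as the monomials $t^\nu$ show. Hence $\mathcal O/\mathcal I$ has length at least $\binom{T+\ell}\ell\ge T^\ell/\ell!$.

Finally, take $\operatorname{codim}G$ general linear combinations of the sections given by the claim. They cut out $\overline G$ as a proper component, with multiplicity at least this length. As $\mathcal M$ is globally generated, the other contributions to their intersection product are non-negative (\cite{fulton} Theorem 12.2). Thus
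$$\frac{T^\ell}{\ell!}(\mathcal M^{\beta+\gamma}\cdot\overline G)\le2^{2g}(\mathcal M^{2g}),$$
and we conclude by (\ref{eq-deg}).
\end{proof}

\section{Proof of Proposition \ref{prop-weak}}\label{sec-proof}

We shall use the following special case of Philippon's criterion.

\begin{theorem}[Philippon, \cite{philippon-crit} Théorème 2.11]\label{thm-crit}
Let $\alpha\in\CC^s$, and let $1\le\sigma<\sigma'$ be real numbers. Suppose that, for every large integer $N$, there is a finite family of polynomials $Q\in\ZZ[t_1,\ldots,t_s]$ such that
\begin{enumerate}
\item each $Q$ has degree and logarithmic height at most $N^\sigma$,
\item each $Q$ satisfies $|Q(\alpha)|\le\exp(-N^{\sigma'})$, and
\item the family has no common zero within distance $\exp(-N^{\sigma'})$ of $\alpha$.
\end{enumerate}
Then $\trdeg_\QQ\QQ(\alpha)\ge\sigma'/\sigma-1$.
\end{theorem}

\subsection{Spreading out}

Let $X$, $K$, and $Y$ be as in Proposition \ref{prop-weak}. We may replace $K$ by a finite extension. If $X$ has a model over $\Qbar$, we may thus assume that its $K$-model comes from a number field contained in $K$.

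Choose, over $K$, a symmetric very ample $\mathcal L$ and data $\theta_l$, $\partial_i$ as in Paragraph \ref{par-family}. For this, take for $\theta_0$ the even part of a section not vanishing at $0$, and take the other $\theta_l$ general. Choose also a $K$-rational basis $d_1,\ldots,d_y$ of $Y_\CC$.

Let $q_1,\ldots,q_p$ be generators of the $K$-algebra $\mathcal O(E_0)$ including the $x_l$ and the $\xi_i$ (Lemma \ref{lem-xi}). Write each $\partial_iq_l$ and each $d_iq_l$ as a polynomial in $q_1,\ldots,q_p$. Let $\alpha\in K^s$ be a tuple containing all the coefficients of these polynomials, and the values $q_l(0)$.

After enlarging $\alpha$, we may assume that $S=\Spec\QQ[\alpha]$ is smooth, that $X$ extends to an abelian scheme over $S$, and that all the above data extend over $S$. We may also assume that the polynomial identities just written, and the properties listed in Paragraph \ref{par-family} and Lemma \ref{lem-xi}, hold on every fiber. If $X$ comes from a number field, we take the constant family.

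We regard $S(\CC)$ as a closed submanifold of $\CC^s$ containing $\alpha$. For $\zeta\in S(\CC)$ near $\alpha$, parallel transport identifies the homology of the fiber $X_\zeta$ with $\Lambda$, compatibly with polarizations. We obtain two subspaces of $H_\CC$ depending holomorphically on $\zeta$: the Hodge filtration $F^0_\zeta$, and the span $Y_\zeta$ of the specializations of $d_1,\ldots,d_y$. At $\zeta=\alpha$, they are $F^0$ and $Y_\CC$.

\subsection{The polynomials}

Fix an integer $c_1>c_0$, where $c_0$ is the constant of Proposition \ref{prop-mult}, and set $T=c_1N$. Choose $\delta$, $D$, $\kappa$ as in (\ref{eq-param}), and let $f$ be given by Proposition \ref{prop-aux} with $c_2=2gc_1$.

The polynomial identities above lift $\partial_i$ and $d_i$ to $\ZZ[t]$-linear derivations of the polynomial ring $\ZZ[t_1,\ldots,t_s,q_1,\ldots,q_p]$. In the computation of $d^\nu(f/\theta_0^D)$ by means of (\ref{eq-alg}), for $|\nu|\le2gT$, there are at most $cN$ steps. Each step increases the degree by at most $c$, and multiplies the sum of the absolute values of the coefficients by at most $cN$. Evaluating at the origin, we obtain polynomials $Q_\nu\in\ZZ[t_1,\ldots,t_s]$ such that
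\begin{equation}\label{eq-size}
\deg Q_\nu\le cN,\qquad\log\operatorname{height}(Q_\nu)\le cN\log N,\qquad|Q_\nu(\alpha)|\le\exp\Big(-\frac{N^\kappa}{y+4}\Big).
\end{equation}
Moreover, $Q_\nu(\zeta)=d^\nu(f_\zeta/\theta_0^D)(0)$ for every $\zeta\in S(\CC)$, where $f_\zeta$ is the combination of the family $\mathcal B(D,N)$ of $X_\zeta$ with the same coefficients as $f$. By linear independence, $f_\zeta\ne0$.

\begin{lemma}\label{lem-nozero}
For $N$ large, the $Q_\nu$ with $|\nu|\le2gT$ have no common zero $\zeta\in S(\CC)$ within distance $\exp(-N)$ of $\alpha$.
\end{lemma}

\begin{proof}
Suppose that $\zeta$ is such a zero. Proposition \ref{prop-mult}, applied to $f_\zeta$ and $W=Y_\zeta$, gives a subgroup $G$ and an abelian subvariety $B\subset X_\zeta$ such that
\begin{equation}\label{eq-obstr}
(c_1N)^\ell\deg B\le c_0\,N^{(g-\beta)\delta+g-\gamma}.
\end{equation}
Set $C=H_1(B,\QQ)$. By (\ref{eq-lie}), we have $\beta<g$.

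\emph{Step 1: $C$ is a Hodge subspace for $X$.} The polarization has determinant $n=(\deg B/\beta!)^2$ on $C\cap\Lambda$, and $n\le N^c$ by (\ref{eq-obstr}). Let $A$ be $n$ times the projector onto $C^\perp$ with kernel $C$. Then $A\in\End_\ZZ(\Lambda)$ and $AF^0_\zeta\subset F^0_\zeta$. The projector is orthogonal for the Hermitian metric of $X_\zeta$, so $\|A\|\le N^c$. As $F^0_\zeta$ is within $c\exp(-N)$ of $F^0$, we get $\|\bar A\|\le N^c\exp(-N)$. For $N$ large, (\ref{eq-dioph}) then forces $\bar A=0$. If instead the family is constant, then $F^0_\zeta=F^0$, and again $\bar A=0$. Hence $C=\ker A$ is a Hodge subspace for $X$, and
\begin{equation}\label{eq-usess}
\dim(Y\cap C)\le\beta y/g<y.
\end{equation}

\emph{Step 2: a lower bound for $\ell$.} Fix a basis $(\lambda_i)$ of $Y\cap\Lambda$. There is a basis $(\lambda_i')$ of $Y_\zeta$ with $|\lambda_i-\lambda_i'|\le c\exp(-N)$. A non-zero minor of the integer matrix $(A\lambda_i)$ has absolute value at least $1$, and differs by at most $N^c\exp(-N)$ from the same minor of $(A\lambda'_i)$. Hence $\dim(Y_\zeta\cap C_\CC)\le\dim(Y\cap C)$. By (\ref{eq-lie}), $C_\CC$ has codimension $\gamma-\beta$ in $\Lie G$. Using (\ref{eq-usess}), we obtain
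$$\ell\ge y-\frac{\beta y}g-(\gamma-\beta)=(g-\beta)\delta+g-\gamma.$$

\emph{Step 3: $\ell\ge1$.} Otherwise $Y_\zeta\subset C_\CC+F^0_\zeta$ by (\ref{eq-lie}), so that $A\lambda_i'\in F^0_\zeta$ for every $i$. By (\ref{eq-usess}), some $A\lambda_i$ is a non-zero element of $\Lambda$, and it lies within $N^c\exp(-N)$ of $F^0_\zeta$. This is impossible for $N$ large. Indeed, as $H_\RR\cap F^0=0$, the distance from $\Lambda\setminus\{0\}$ to $F^0_\zeta$ is bounded below for $\zeta$ near $\alpha$.

Steps 2 and 3 contradict (\ref{eq-obstr}), since $c_1>c_0$.
\end{proof}

\subsection{Conclusion}

Add to the $Q_\nu$ a fixed finite set of equations of $S$ with integer coefficients. These vanish at $\alpha$. By (\ref{eq-size}) and Lemma \ref{lem-nozero}, the resulting family satisfies the hypotheses of Theorem \ref{thm-crit} for any $1<\sigma<\sigma'<\kappa$. Hence $\trdeg_\QQ K\ge\kappa-1$. As $\kappa$ is only subject to (\ref{eq-param}), this proves Proposition \ref{prop-weak}, and with it Theorem \ref{thm-main}. \qed

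\part{Applications to periods and modular functions}

\section{Values of $\varphi_g$ and $\varphi_F$}\label{sec-values}

In this section we construct subspaces of small defect, and we deduce the theorems of the introduction.

\subsection{Quotients of periods}

Let $X$ be an admissible abelian variety over $k\subset\CC$. Let $\mathcal P^0(X/k)\subset\mathcal P(X/k)$ be the field generated over $k$ by the quotients of its non-zero periods. The de Rham coordinates of a vector of $H^r$ are rational combinations of periods. After division by one fixed non-zero period, they lie in $\mathcal P^0(X/k)$. The complex span of any subspace of $H^r$ is therefore defined over this field, and Theorem \ref{thm-main} gives
\begin{equation}\label{eq-ratio}
\trdeg_\QQ\mathcal P^0(X/k)\ge\mu(Y)
\end{equation}
for every non-zero proper semistable subspace $Y$ of $H^r=H_1(X^r,\QQ)$. We use the convention of Paragraph \ref{conv-hodge} throughout.

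\subsection{The Siegel case}

By (\ref{eq-fonseca}), Theorem \ref{intro-siegel} follows from the case $F=\QQ$ of the next result.

\begin{theorem}\label{thm-real}
Let $X$ be an admissible abelian variety over $k\subset\CC$. Suppose that $\End^0(X_\CC)$ is a totally real field $F$ of degree $e<\dim X$. Then $\trdeg_\QQ\mathcal P^0(X/k)\ge3$.
\end{theorem}

\begin{proof}
A polarization is the trace of a non-degenerate alternating $F$-bilinear form $\Psi$ on $H$. Write $\dim_FH=2m$, so that $m\ge2$. The space $H\otimes_FH$ is the homology of $X^{2m}$, an abelian variety of dimension $2em^2$. Let $Y\subset H\otimes_FH$ be the space of alternating tensors killed by $\Psi$. It has dimension $e(2m^2-m-1)$ over $\QQ$.

Let $R\subset H$ be an $F$-subspace of dimension $r\le2m-1$. An alternating tensor in $H\otimes_FR$ lies in $\bigwedge_F^2R$, and
$$\frac{r(r-1)}2\le r(m-1)\le\frac{2m^2-m-1}{4m^2}\cdot2mr.$$
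Thus $Y$ is semistable.

For each embedding $\sigma$ of $F$, the component $F^0_\sigma$ is Lagrangian of dimension $m$, so $\bigwedge^2F^0_\sigma$ lies both in $Y_\CC$ and in the Hodge filtration. Hence
$$\df Y\le e(2m^2-m-1)-em(m-1)=e(m^2-1),$$
and
$$\mu(Y)\ge\frac{(2m^2-m-1)(2m^2+m+1)}{2m^2(m^2-1)}=2+\frac{3m+1}{2m^2(m+1)}>2.$$
We conclude by (\ref{eq-ratio}).
\end{proof}

\subsection{The unitary case}

Suppose that $M=\End^0(X_\CC)$ is a CM field of degree $2e$, and that $m=\dim_MH\ge2$. For each of the $e$ pairs $\{\sigma,\bar\sigma\}$ of complex embeddings of $M$, set $p_\sigma=\dim F^0_\sigma$ and $q_\sigma=\dim F^0_{\bar\sigma}=m-p_\sigma$. Then $d=\sum p_\sigma q_\sigma$ is the dimension of the corresponding unitary Shimura variety.

\begin{theorem}\label{thm-unitary}
With the above notation, if $X$ is admissible, then
$$\trdeg_\QQ\mathcal P^0(X/k)\ge\frac{e(m^2-1)}{2d}.$$
\end{theorem}

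\begin{proof}
Let $Y$ be the space of symmetric tensors in $H\otimes_MH=H_1(X^m,\QQ)$. If $R\subset H$ has dimension $r\ge1$ over $M$, then $Y\cap(H\otimes_MR)=\operatorname{Sym}^2_MR$. This is the fraction $(r+1)/2m$ of $H\otimes_MR$, which increases with $r$. Thus $Y$ is semistable.

We have $\dim Y=em(m+1)$, $\operatorname{codim}Y=em(m-1)$, and $\dim X^m=em^2$. The intersection of $Y_\CC$ with the Hodge filtration is the sum of the spaces $\operatorname{Sym}^2F^0_\sigma$ over all embeddings $\sigma$. Therefore
$$\df Y=\sum\big(m(m+1)-p_\sigma(p_\sigma+1)-q_\sigma(q_\sigma+1)\big)=2d,$$
and we conclude by (\ref{eq-ratio}).
\end{proof}

\subsection{The Hilbert-Blumenthal case}

Let $F$ be totally real of degree $g\ge1$, and let $\tau\in\HH^g$. The homology of $X_\tau$ is $H=F^2$, mapped to $\CC^g$ by $(x,x')\mapsto(\sigma_j(x)+\tau_j\sigma_j(x'))_j$. Thus $H_\CC=\bigoplus_jH_j$, with $H_j=\CC^2$, and $F^0$ is the sum of the lines $\CC(\tau_j,-1)\subset H_j$.

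\begin{theorem}\label{thm-hilbert}
Suppose that $\tau$ is algebraic and that $\End^0(X_\tau)=F$. Let $P\in F[x]$ be irreducible of degree $n$, and let $a$ be the number of indices $j$ such that $P^{\sigma_j}(\tau_j)=0$. Then, for every model of $X_\tau$ over a subfield $k$ of $\CC$,
$$\trdeg_\QQ\mathcal P^0(X_\tau/k)\ge\frac{gn}{gn-2a}.$$
\end{theorem}

\begin{proof}
Let $L=F(\xi)$, where $\xi$ is a root of $P$. The space $H\otimes_FL=L^2$ is the homology of $X_\tau^n$, an abelian variety of dimension $gn$ on which $L$ acts up to isogeny. Set
$$Y=L\cdot(\xi,-1)\subset L^2,$$
so that $\dim Y=\operatorname{codim}Y=gn$. An $L$-stable Hodge subspace is of the form $H\otimes_FJ$, where $J$ is an ideal of the field $L$; it is therefore $0$ or $L^2$. By Lemma \ref{lem-sym}, $Y$ is semistable.

We have $L^2\otimes_\QQ\CC=\bigoplus_\phi\CC^2$, where $\phi$ runs over the complex embeddings of $L$. If $\phi$ extends $\sigma_j$, the corresponding component of $Y_\CC$ is $\CC(\phi(\xi),-1)$, and that of the Hodge filtration is $\CC(\tau_j,-1)$. These lines coincide for exactly $a$ embeddings $\phi$. Hence $\df Y=gn-2a$, and we conclude by (\ref{eq-ratio}).
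\end{proof}

Theorem \ref{intro-hilbert} follows by (\ref{eq-fonseca}). In case (1), we have $n=3$ and $a=g$. In case (2), we take for $P$ the quadratic equation over $F$ of the CM point, so that $n=2$ and $a=g-1$.

\begin{obs}\label{rem-dense}
Let $g\ge2$, let $(\tau_1^0,\tau_2,\ldots,\tau_g)$ be a CM point with quadratic equation $P$, and let $\widetilde L\subset\CC$ be the Galois closure of its CM field. If $\tau_1\in\HH\setminus\widetilde L$, then $\tau=(\tau_1,\ldots,\tau_g)$ satisfies $\End^0(X_\tau)=F$.

Indeed, a rational endomorphism $A$ of $H$ preserving $F^0$ also preserves the image of $F^0$ under an automorphism of $\CC$ which fixes $\widetilde L$ and moves $\tau_1$. It thus preserves $H_1+F^0$, its complex conjugate, and their intersection $H_1$. By Galois conjugation it preserves every $H_j$, so it is $F$-linear. If $A$ were not scalar, the equation of its eigenlines would have the root $\tau_2$ at $\sigma_2$, and would thus be proportional to $P$. This would give $P^{\sigma_1}(\tau_1)=0$, contrary to the choice of $\tau_1$.

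Since CM points are dense, so are the points covered by Theorem \ref{intro-hilbert} (2).
\end{obs}

\subsection{The elliptic case: proof of Theorem \ref{intro-cubic}}\label{par-elliptic}

Let $\tau\in\HH$ be cubic, so that $\End^0(X_\tau)=\QQ$. Write $E_{2n}$ for $E_{2n}(\tau)$, and set
$$k=\QQ(i,\tau,\pi E_2,\pi^2E_4,\pi^3E_6).$$
The lattice $\sqrt\pi\,(\ZZ+\tau\ZZ)$ has Weierstrass invariants $g_2=\frac43\pi^2E_4$ and $g_3=\frac8{27}\pi^3E_6$, which define a model of $X_\tau$ over $k$. By Legendre's relation, its periods and quasi-periods are $\sqrt\pi$ times
$$1,\qquad\tau,\qquad\frac{\pi E_2}3,\qquad\frac{\tau\pi E_2}3-2i.$$
Hence $\mathcal P^0(X_\tau/k)=k$. Theorem \ref{thm-hilbert}, with $g=1$, $n=3$, and $a=1$, gives $\trdeg_\QQ k\ge3$. Thus $\pi E_2$, $\pi^2E_4$, and $\pi^3E_6$ are algebraically independent.

In particular $E_4E_6\ne0$, and the classical formulas
$$(2\pi i)^2E_4=\frac{j'^2}{j(j-1728)},\qquad(2\pi i)^3E_6=-\frac{j'^3}{j^2(j-1728)},$$
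$$2\pi iE_2=6\frac{j''}{j'}-4\frac{j'}j-3\frac{j'}{j-1728}$$
show that $k\subset\QQ(i,\tau,j(\tau),j'(\tau),j''(\tau))$. Therefore $j(\tau)$, $j'(\tau)$, and $j''(\tau)$ are algebraically independent. \qed

\end{document}
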